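\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cO}{\mathcal O}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\reg}{\mathrm{reg}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Bs}{Bs}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{question}{Question}[section]
\theoremstyle{definition}
\newtheorem{example}{Example}[section]
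\numberwithin{equation}{section}

\begin{document}

\title[Effective almost abelianity]{Effective almost abelianity for compact K\"ahler varieties with nef anticanonical bundle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $(X,\Delta)$ be a compact K\"ahler log canonical pair of dimension $n$ with $-(K_X+\Delta)$ nef. By the work of Fu-Guo-Song-Wang and its successors, $\pi_1(X)$ is almost Abelian. We prove that it has a normal Abelian subgroup of index at most $\exp(c\,n^5\log^2 2n)$, where $c$ is an absolute constant, and that this subgroup can be taken torsion-free if $X$ is klt. The index can be exponential in $n$, so the logarithm of the optimal bound grows polynomially. The main ingredient is that an Abelian group acting freely on a klt Calabi-Yau $n$-fold of irregularity zero has order at most $(2n)^{120n^2}$, provided it is finite. For actions with fixed points, and for the fundamental group of the regular locus, doubly exponential orders occur.
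\end{abstract}

\maketitle

\section{Introduction}

All varieties are defined over $\C$, and line bundles are written additively. A \emph{Calabi-Yau variety} is a normal projective klt variety $X$ with $K_X\sim_\Q0$. We put $q(X)=h^1(X,\cO_X)$. A \emph{fibration} is a dominant rational map with irreducible general fibres, taken up to birational change of the base; it may be constant or birational. We write $D\preceq D'$ if $D'-D$ is pseudoeffective. A $\Q$-divisor is \emph{$\Q$-effective} if it is $\Q$-linearly equivalent to an effective one, and \emph{movable} if its stable base locus has codimension at least two. Multiples of $\Q$-divisors are always sufficiently divisible.

\subsection{Motivation}
P\u aun \cite{Pau97,Pau17} proved that a compact K\"ahler manifold with nef anticanonical bundle has almost Abelian fundamental group. Fu-Guo-Song-Wang \cite[Theorem 1.1, Corollary 1.1]{FGSWa} extended this to compact K\"ahler log canonical (lc) pairs $(X,\Delta)$ with $X$ klt and $-(K_X+\Delta)$ nef. They assumed a conjecture on RCD spaces, except when $X$ is smooth or three-dimensional. The qualitative question has since been settled.
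\begin{itemize}
\item Guo-Song-Sturm \cite{GSS} constructed the required RCD structures and obtained almost abelianity in all dimensions.
\item These varieties are special, even when $X$ is not klt \cite[Theorem 3.3]{FGSWa}, and Campana's Abelianity conjecture for special manifolds is proved in the preprint \cite{OAIa}.
\item For projective $X$, the group $\pi_1(X_\reg)$ and its orbifold versions are treated in \cite{FGSWb,BF,FS}.
\end{itemize}
This leaves the quantitative side of the theorem.

\begin{question}
How large can the least index of an Abelian subgroup of $\pi_1(X)$ be, in terms of $\dim X$? How large can $\pi_1(X)$ be when it is finite?
\end{question}

The Margulis lemma \cite{KW}, which underlies the metric proofs, bounds the index of a \emph{nilpotent} subgroup. Its constant comes from a compactness argument, and it says nothing about the order of a finite Abelian group. Explicit bounds for log Calabi-Yau surfaces are given in \cite{GLM}. Braun-Figueroa \cite{BF} bound the index of a solvable subgroup when the coregularity is at most two.

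\subsection{Main results}

\begin{theorem}\label{thm:main}
There is an absolute constant $c$ with the following property. Let $X$ be a compact normal K\"ahler variety of dimension $n\ge1$, and let $\Delta$ be an effective $\R$-divisor such that $(X,\Delta)$ is lc and $-(K_X+\Delta)$ is nef. Then $\pi_1(X)$ has a normal Abelian subgroup $\Lambda$, generated by at most $2n$ elements, with
\[
[\pi_1(X):\Lambda]\le\exp\bigl(c\,n^5\log^2 2n\bigr).
\]
If $X$ is klt, one can take $\Lambda\simeq\Z^{2q}$ for some $0\le q\le n$.
\end{theorem}

When $X$ is klt, the theorem also bounds the order of every finite subgroup of $\pi_1(X)$. Its main ingredient is the following estimate.

\begin{theorem}\label{thm:free}
Let $X$ be a Calabi-Yau variety of dimension $n\ge2$ with $q(X)=0$, and let $G$ be a finite group acting freely on $X$.
\begin{enumerate}
\item If $G$ is Abelian, then $|G|\le(2n)^{120n^2}$.
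\item In general $|G|\le\exp(c_1n^4\log^22n)$, with $c_1$ an absolute constant.
\end{enumerate}
\end{theorem}

Applying (1) to the maximal Abelian \'etale cover, we get:

\begin{corollary}
A Calabi-Yau variety $X$ of dimension $n\ge2$ with finite fundamental group satisfies $|H_1(X,\Z)|\le(2n)^{120n^2}$.
\end{corollary}

The examples in Appendix \ref{app:ex} show how far these statements can be improved.
\begin{itemize}
\item The least index in Theorem \ref{thm:main} can be $6^{\lfloor n/2\rfloor}$. Thus a bound of the shape $\exp(n^{O(1)})$ is the correct one. We do not determine the optimal power of $n$.
\item Without freeness, $G$ can be cyclic of order at least $2^{2^n}$. Hence Theorem \ref{thm:free} cannot follow from any bound valid for all finite automorphism groups. Likewise, $\pi_1(X_\reg)$ can have torsion of doubly exponential order.
\item The klt assumption in the last assertion of Theorem \ref{thm:main} is necessary, already for $n=3$.
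\end{itemize}

\subsection{Strategy and main idea of the proof}
Known structure results, among them those of the preprints \cite{FGSWa,FGSWb,HX}, reduce both theorems to the case of a free Abelian action that preserves a volume form. The passage to non-Abelian groups uses a theorem of Pyber \cite{Pyb}. It relies on the classification of finite simple groups, and it is the only reason why $c$ and $c_1$ are left unspecified.

For a big divisor $L$, let $\tau(L)$ be its largest asymptotic multiplicity at a very general point. Consider the diagonal quotient $\phi:X\times X\to Z=(X\times X)/G$. We prove two opposite inequalities for big divisors $L$ on $Z$ that are symmetric in the two factors.
\begin{itemize}
\item[(a)] For \emph{every} such $L$, we have $\tau(\phi^*L)\le n^22^{3n+5}\,\tau(L)$.
\item[(b)] For \emph{some} such $L$, we have $\tau(\phi^*L)\ge(2n)^{-22n}|G|^{1/2n}\,\tau(L)$.
\end{itemize}
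Inequality (b) is easy if the Seshadri constant of $L$ is comparable to $\tau(L)$. Otherwise $L$ is small on the fibres $F$ of a fibration. We choose $L$ so that these fibres have the least possible dimension. This forces $F$ to be of log general type, with a log canonical divisor of very small $\tau$. We do not exclude such fibres, which would require a boundedness theorem and lose control of the constants. We show instead that they carry no torsion line bundles. The \'etale cover $\phi$ then comes from the base of the fibration, where $L$ is large.

Several ideas are borrowed. Diagonal quotients of self-products, and the drop in rank of jets along diagonals, come from the recent work on the index and non-vanishing conjectures; see \cite{OAIb,UI,Jet}. Sections vanishing to high order along the diagonal of a Calabi-Yau variety are constructed by K. Xu \cite{Xu}, and Lemma \ref{lem:diag} is a variant of such a count. Proposition \ref{prop:short} follows the differentiation method of \cite{EKL}, as developed in \cite{HK,Nak,AI}. Lemma \ref{lem:torsion} uses Koll\'ar's way of producing sections on \'etale covers \cite{Kol93}. Our main contribution is (b), which is Theorem \ref{thm:growth}.

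Section \ref{sec:fib} studies $\tau$ along fibrations, and Section \ref{sec:growth} proves (b). In Section \ref{sec:final} we prove (a) and the main theorems.

\section{Multiplicities along a fibration}\label{sec:fib}

\subsection{The invariant \texorpdfstring{$\tau$}{tau}}
Let $D$ be a $\Q$-effective $\Q$-Cartier divisor on a normal projective variety $Z$ of dimension $m$. For very general $x\in Z$, put
\[
\tau(D)=\sup\bigl\{\ord_x(v)/k\ :\ k\ge1,\ 0\ne v\in H^0(Z,kD)\bigr\}.
\]
This number is finite, independent of $x$, and depends only on the $\Q$-linear equivalence class of $D$. It is homogeneous and superadditive. It is unchanged by birational pullback, and does not decrease under pullback by a surjective morphism. Counting jets gives $\vol(D)\le\tau(D)^m$.

We use three standard results throughout.
\begin{itemize}
\item (\cite{BCHM}.) A Calabi-Yau variety $Z$ has a small $\Q$-factorialization. A big $\Q$-Cartier divisor $D$ on $Z$ has a finitely generated section ring, and its ample model is a birational contraction of $Z$. If $Z$ is $\Q$-factorial, some $D$-MMP ends with a semiample divisor. Note that birational contractions of $Z$ are crepant, so their targets are Calabi-Yau.
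\item (\cite{BDPP}.) A real divisor class on a projective manifold is pseudoeffective if and only if it is nonnegative on every covering family of irreducible curves.
\item (\cite{CP}.) Let $(W,E)$ be a projective log smooth pair with $E$ reduced and $K_W+E$ pseudoeffective. Then every torsion-free quotient of $\Omega^1_W(\log E)$ has pseudoeffective determinant.
\end{itemize}

\begin{lemma}\label{lem:tensor}
Let $X$ be a Calabi-Yau variety of dimension $n$ and $D$ a $\Q$-Cartier Weil divisor. Let $\sigma:X'\to X$ be the blow-up of a finite, possibly empty, set $S\subset X_\reg$, with exceptional divisor $E_S$. Suppose that $(\Omega^1_{X_\reg})^{\otimes w}\otimes\cO(D)$ has a nonzero section vanishing to order at least $\mu$ at each point of $S$. Then $\sigma^*D-(\mu-(n-1)w)E_S$ is pseudoeffective.
\end{lemma}

\begin{proof}
Let $\pi:W\to X'$ be a log resolution with reduced exceptional divisor $E$. Since $X$ is klt, $K_W+E$ is $\Q$-effective. The section defines a saturated line bundle $\mathcal L\subset\Omega^1_W(\log E)^{\otimes w}$ with $\mu E_S-\sigma^*D\preceq\pi_*c_1(\mathcal L)$.

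Let $\alpha$ be a movable curve class on $W$. By \cite{CP}, the maximal $\alpha$-slope of $\Omega^1_W(\log E)$ is at most $(K_W+E)\cdot\alpha$. Maximal slopes are additive under tensor products \cite{GKPb}, so $\mathcal L\cdot\alpha\le w(K_W+E)\cdot\alpha$. Hence $\mathcal L\preceq w(K_W+E)$. Now push forward to $X'$ and use $K_{X'}\sim_\Q(n-1)E_S$.
\end{proof}

\subsection{Short curves}
In the rest of this section, $Z$ is a $\Q$-factorial Calabi-Yau variety of dimension $m\ge4$. If $D$ is a big $\Q$-divisor, then on a sufficiently high resolution $\pi:W\to Z$ we have
\[
\pi^*D=D^++D^-,\qquad H^0(W,kD^+)=H^0(Z,kD),
\]
with $D^+$ semiample and big, and $D^-\ge0$.

Given a fibration $f:Z\dashrightarrow B$, we take $B$ smooth and projective, and we assume that $g=f\circ\pi$ is a morphism. We write $f^*=\pi_*g^*$. The letter $x$ denotes a very general point of $W$, the fibre of $g$ through $x$ is $F$, and $d=\dim F$. Define
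\[
\tau_f(D)=\tau(D^+|_F).
\]
This does not depend on the models chosen. If $D'$ is big and $D-D'$ is $\Q$-effective, then comparing moving parts shows that $D^+-D'^+$ is $\Q$-effective. Hence $\tau_f(D')\le\tau_f(D)$. For $0\ne v\in H^0(Z,kD)$ we have
\begin{align}
\ord_x(v|_F)&\le k\tau_f(D)\quad\text{if }v|_F\neq0,\label{eq:res}\\
\ord_F(v)&\ge\ord_x(v)-k\tau_f(D).\label{eq:along}
\end{align}
The second inequality holds because $F$ has trivial normal bundle, so the coefficients of the leading term of $v$ along $F$ are sections of $kD^+|_F$.

Fix a big $\Q$-divisor $L$ and a real number $s>0$. An irreducible curve $C\subset W$ through $x$ is \emph{short at $x$} if $L^+\cdot C\le s\mult_xC$.

\begin{proposition}\label{prop:short}
There is a fibration $f$ of $Z$ such that:
\begin{enumerate}
\item $\tau_f(L)\le(m+1)s$;
\item every short curve at a very general point $x$ lies in the fibre $F$;
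\item if $f'$ is a fibration with $\tau_{f'}(L)<s$, then its fibre $F'$ through $x$ lies in $F$.
\end{enumerate}
\end{proposition}

\begin{proof}
Items (1) and (2) are proved in Appendix \ref{app:short}. For (3), assume $\dim F'>0$ and blow up $x\in F'$, with exceptional divisor $E_x$. The divisor $L^+|_{F'}$ is big and has $\tau<s$, so $L^+|_{F'}-sE_x$ is not pseudoeffective. It is therefore negative on a covering family of curves. These curves pass through $x$, because $L^+$ is nef, and they are short at $x$. Now apply (2).
\end{proof}

\subsection{Vertical divisors}
Let $f$ be a fibration with $0<d<m$. A divisor is \emph{vertical} if none of its components dominates $B$. Let $T_\cF\subset T_Z$ be the saturated subsheaf tangent to the fibres, and put $K_\cF=-\det T_\cF$. The differential $T_Z/T_\cF\to f^*T_B$ is defined in codimension one and is generically invertible. Hence
\begin{equation}\label{eq:KF}
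K_\cF\preceq-f^*K_B.
\end{equation}

For a big $\Q$-divisor $D$, put $V_k=H^0(Z,kD)$, and let $R_k$ be the dimension of its restriction to a general fibre. Restriction to the fibres defines a rational map $\psi_k$ from $Z$ to the Grassmannian of $R_k$-dimensional quotients of $V_k$, and $\psi_k$ factors through $B$. Let $M_k(D)$ be the pullback of a general Pl\"ucker hyperplane section, divided by $kR_k$. This is an effective vertical $\Q$-divisor.

\begin{lemma}\label{lem:vertical}
The divisor $K_\cF$ is pseudoeffective. Moreover:
\begin{enumerate}
\item $M_k(D)\preceq D+\tau_f(D)K_\cF$ for every $k$;
\item $\tau(D)\le\tau_f(D)+5m\,\tau(M_k(D))$ for some $k$.
\end{enumerate}
\end{lemma}

\begin{proof}
Remove from $Z_\reg$ a subset of codimension two, so that $T_\cF$ is a subbundle and $\psi_k$ is a morphism. The inclusion $T_\cF\subset T_Z$ gives a nonzero section of $\Omega^{m-d}_Z\otimes\cO(K_\cF-K_Z)$. By Lemma \ref{lem:tensor}, $K_\cF$ is pseudoeffective.

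(1) Put $R=R_k$ and $r=\lfloor k\tau_f(D)\rfloor$. Let $J$ be the bundle of $r$-jets of $kD$ along the leaves of $T_\cF$. It has a filtration with quotients $\Sym^iT_\cF^*\otimes\cO(kD)$, $0\le i\le r$. By \eqref{eq:res}, the kernel of $V_k\to J_x$ consists of the sections vanishing on $F$. So $V_k\otimes\cO\to J$ factors through a generically injective map from the pullback of the universal quotient bundle.

Take the $R$-th exterior power of this map, and then its first nonzero component for the induced filtration of $J^{\otimes R}$. We obtain a nonzero section of
\[
(T^*_\cF)^{\otimes w}\otimes\cO\bigl(kR(D-M_k(D))\bigr)\qquad\text{for some }w\le rR.
\]
We also have
\[
T_\cF^*\simeq\textstyle\bigwedge^{d-1}T_\cF\otimes\cO(K_\cF)\subset\Omega_Z^{m-d+1}\otimes\cO(K_\cF-K_Z).
\]
By Lemma \ref{lem:tensor}, $kR(D-M_k(D))+wK_\cF$ is pseudoeffective. This proves (1).

(2) We may assume that $\delta=\tau(D)-\tau_f(D)>0$. By \eqref{eq:along}, for large $l$ there is $0\ne v\in V_l$ with $e:=\ord_F(v)\ge\frac34l\delta$. Put $k=(m+1)l$. For large $j$, the number $R_j$ is given by the Hilbert polynomial of the image of $F$ in the ample model of $D$, which has degree $d$. Since $(1+1/m)^d<3$, we may assume that $R_k\le3R_{ml}$.

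Choose $R_{ml}$ elements of $V_{ml}$ that are linearly independent over $\C(B)$ and multiply them by $v$. Complete the products to a family of $R_k$ elements of $V_k$ that are linearly independent over $\C(B)$. The wedge product of this family is a Pl\"ucker coordinate whose pullback to $B$ is nonzero.

Near $y=g(x)$, the quotient bundle has a frame whose restrictions to $F$ are linearly independent. In this frame, a section vanishing to order $e$ along $F$ has coefficients in $\mathfrak m_y^e$. So our Pl\"ucker coordinate vanishes at $y$ to order at least $eR_{ml}$. Therefore
\[
\tau(M_k(D))\ge\frac{eR_{ml}}{kR_k}\ge\frac{\delta}{4(m+1)}\ge\frac{\delta}{5m}.\qedhere
\]
\end{proof}

\begin{proposition}\label{prop:base}
Let $L$, $s$ and $f$ be as in Proposition \ref{prop:short}, and assume $0<d<m$. Put $a=\tau_f(L)$ and $\lambda=4m^2/s$, and assume $\lambda a\le1/2$. Then every sufficiently high smooth model $B$ carries a nef real class $H$ such that:
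\begin{enumerate}
\item $H^{\dim B}\ge(s/2m)^{\dim B}$;
\item $K_B+\lambda H$ is pseudoeffective;
\item $K_\cF\preceq2\lambda L$ and $f^*H\preceq2L$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $(Z_0,L_0)$ be the ample model of $L$. By flattening, we may assume that the closure $U\subset Z_0\times B$ of the graph of $f$ is flat over $B$. For large $k$, the direct image $\cQ_k$ of $kL_0|_U$ is a locally free quotient of $H^0(Z,kL)\otimes\cO_B$ of rank $R_k$, and the higher cohomology on the fibres vanishes. So $H_k=c_1(\cQ_k)/kR_k$ is nef, and $f^*H_k\equiv M_k(L)$.

Let $C\subset B$ be an irreducible curve with normalization $\tilde C$, and put $U_C=U\times_B\tilde C$. Then $\deg\cQ_k|_{\tilde C}=\chi(U_C,kL_0)-R_k\chi(\cO_{\tilde C})$. Hence $H_k$ converges to a nef class $H$ with
\begin{equation}\label{eq:H}
H\cdot C=\frac{L_0^{d+1}\cdot U_C}{(d+1)\,(L^+)^d\cdot F}.
\end{equation}
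Lemma \ref{lem:vertical}(1) gives $f^*H\preceq L+aK_\cF$.

We claim that every curve $C$ through $y=g(x)$ satisfies
\begin{equation}\label{eq:sesh}
H\cdot C\ge\frac{s}{2m}\mult_yC.
\end{equation}
Let $c_i\in\tilde C$ be the points over $y$, and let $\mu_i$ be the multiplicities of the corresponding branches. Let $T$ be a resolution of the main component of $W\times_B\tilde C$ that does not change the smooth locus. It is birational to $U_C$, and its fibre over each $c_i$ is $F$. The ideal $\mathfrak a=\mathfrak m_x\cO_T$ has the form $(z_1,\dots,z_d,t^{\mu_i})$ at $(x,c_i)$, where $t$ is a coordinate on $\tilde C$.

Let $E_x$ be the divisor of $\mathfrak a$ on a log resolution. A curve through a general point of this resolution on which $L^+-sE_x$ is negative would map to a short curve at $x$ not contained in $F$. Hence $L^+-sE_x$ is pseudoeffective. Since $L^+|_T$ is big, for every rational $0<s'<s$ some multiple $kL^+|_T$ has a nonzero section in the integral closure of $\mathfrak a^{ks'}$.

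Near the fibre over $c_i$, write this section as $t^{e_i}u$ with $u|_F\ne0$. Giving weight $1$ to each $z_j$ and weight $1/\mu_i$ to $t$, we find $e_i/\mu_i+\ord_x(u|_F)\ge ks'$. Thus $e_i\ge\mu_ik(s'-a)$. Intersect the divisor of the section with $(L^+)^d$ and let $s'\to s$. As $L^+$ is nef, we get
\[
(L^+)^{d+1}\cdot T\ge(s-a)\,\mult_yC\cdot\bigl((L^+)^d\cdot F\bigr).
\]
Since $a\le s/2$ and $d+1\le m$, this and \eqref{eq:H} prove \eqref{eq:sesh}. So the Seshadri constant of $H$ at $y$ is at least $s/2m$, which gives (1).

If (2) fails, there is a curve $C$ through a very general point $y$ with $-K_B\cdot C>\lambda H\cdot C$. The Miyaoka-Mori theorem \cite[II.5.8]{Kol96} gives a rational curve $C'$ through $y$ with
\[
H\cdot C'\le2\dim B\,\frac{H\cdot C}{-K_B\cdot C}<\frac{2m}{\lambda}=\frac{s}{2m}.
\]
This contradicts \eqref{eq:sesh}.

Finally, \eqref{eq:KF} and (2) give $K_\cF\preceq\lambda f^*H\preceq\lambda L+\lambda aK_\cF$. Since $\lambda a\le1/2$, we get $K_\cF\preceq2\lambda L$, and then $f^*H\preceq L+aK_\cF\preceq2L$.
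\end{proof}

\section{Growth of multiplicities under \'etale covers}\label{sec:growth}

The goal of this section is the following theorem.

\begin{theorem}\label{thm:growth}
Let $Z$ be a $\Q$-factorial Calabi-Yau variety of dimension $m\ge4$ with $K_Z\sim0$, on which every big $\Q$-divisor is movable. Let $\iota$ be an involution of $Z$. Then there is a big $\Q$-divisor $L$ with $\iota^*L\sim_\Q L$ such that
\[
\tau(\phi^*L)\ge m^{-11m}(\deg\phi)^{1/m}\,\tau(L)
\]
for every connected finite \'etale Galois cover $\phi:\tilde Z\to Z$ with Abelian group.
\end{theorem}

The assumption that $\phi$ is \'etale enters through the next lemma.

\begin{lemma}\label{lem:torsion}
Let $F$ be a projective manifold of positive dimension with $H^0(F,K_F)\ne0$. Let $D$ be a big effective integral divisor with $\tau(K_F+D)<1/2$. Then $\Pic(F)$ is torsion-free.
\end{lemma}

\begin{proof}
The asymptotic multiplier ideal $\mathcal J=\mathcal J(\|D\|)$ contains $\cO(-D)$. Let $\eta$ be a torsion line bundle. By Nadel vanishing \cite[Theorem 11.2.12]{Laz}, the sheaves $\cO(K_F+D+j\eta)\otimes\mathcal J$, $j\in\Z$, have no higher cohomology. They all have the same Euler characteristic, and the one with $j=0$ has a nonzero section. So there are effective divisors $D_j\sim K_F+D+j\eta$, which we choose periodic in $j$.

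The divisor $2D_j$ has $\tau<1$, so it does not move. Hence $D_{j-1}+D_{j+1}=2D_j$. A periodic arithmetic progression of divisors is constant, so $\eta\sim D_1-D_0=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:growth}]
Put $Q=m^9$, and call a divisor \emph{invariant} if its $\Q$-linear equivalence class is fixed by $\iota$.

\smallskip
\emph{Step 1: the choice of $L$.} Let $b\in\{1,\dots,m\}$ be the largest integer for which there is an invariant big $\Q$-divisor $L$ such that
\[
\tau_{f'}(L)\ge Q^{-b}\tau(L)\quad\text{for all fibrations $f'$ with base of dimension $<b$}.
\]
The value $b=1$ is admissible. Fix such an $L$, and put
\[
\tau=\tau(L),\qquad s=\frac{Q^{-b}\tau}{3m},\qquad\lambda=\frac{4m^2}{s}.
\]
Since $18m^2Q^m\le m^{11m}$, it suffices to prove
\begin{equation}\label{eq:goal}
\tau(\phi^*L)\ge(\deg\phi)^{1/b}\,\frac{s}{6m}.
\end{equation}

Let $f:Z\dashrightarrow B$ be given by Proposition \ref{prop:short}. We have $\tau_f(L)\le(m+1)s<Q^{-b}\tau$, so $\dim B\ge b$. If $b=m$, there are no short curves at $x$. Then $\vol(L)\ge s^m$ and $\vol(\phi^*L)\ge s^m\deg\phi$, which gives \eqref{eq:goal}. From now on we assume $b<m$.

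\smallskip
\emph{Step 2: the fibration $f$ is small for other divisors too.} Let $D$ be an invariant $\Q$-divisor and $t>0$ a rational number. We claim:
\begin{equation}\label{eq:persist}
\left.\begin{array}{r}D-tL\ \text{is $\Q$-effective}\\ \tau(D)\le32mt\tau\end{array}\right\}
\ \Longrightarrow\ \tau_f(D)\le\frac{96m^2}{Q}\,ts.
\end{equation}
Indeed, by the maximality of $b$ there is a fibration $f'$, with base of dimension at most $b$, such that
\[
\tau_{f'}(D)<Q^{-b-1}\tau(D)\le96m^2ts/Q<ts.
\]
Then $\tau_{f'}(L)<s$, so the fibres of $f'$ lie in those of $f$ by Proposition \ref{prop:short}(3). Comparing dimensions gives $f'=f$ and $\dim B=b$. This proves \eqref{eq:persist}.

Take $D=L$ and $t=1$. Then $\dim B=b$, and $a=\tau_f(L)$ satisfies $a<Q^{-b-1}\tau=3ms/Q$. Hence
\begin{equation}\label{eq:la}
\lambda a\le12m^{-6}<1/300,
\end{equation}
and Proposition \ref{prop:base} applies. Also $\tau_{f\circ\iota}(L)=a<s$, so $f\circ\iota$ and $f$ are the same fibration. In particular $\iota$ preserves vertical divisors.

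\smallskip
\emph{Step 3: some effective vertical divisor is big.} Let $\theta\le\tau$ be the supremum of $\tau(M)$ over all effective vertical $\Q$-divisors $M$ such that $L-M$ is big. Fix $t_0=2^{-j_0}\le1$ with
\[
t_0(16m\tau)^m<\vol(L).
\]
Choose such a divisor $M$ with $\tau(M)\ge\theta-t_0\tau$. Replacing it by $(M+\iota^*M)/2$, we may assume that it is invariant. Put $N=L-M$ and $D_t=N+tL$. We show by induction that
\begin{equation}\label{eq:ind}
\tau(D_t)\le16mt\tau\qquad\text{for }t=1,\tfrac12,\tfrac14,\dots,t_0.
\end{equation}

For $t=1$ we have $\tau(D_1)\le2\tau$. Suppose that \eqref{eq:ind} holds for $2t$. Then $\tau(D_t)\le\tau(D_{2t})\le32mt\tau$, so \eqref{eq:persist} applies to $D_t$. It gives $\tau_f(D_t)\le t\tau$ and, by Proposition \ref{prop:base}(3),
\[
\tau_f(D_t)K_\cF\preceq\frac{768m^4}{Q}\,tL\preceq\frac34\,tL.
\]
Let $M'=M_k(D_t)$ be as in Lemma \ref{lem:vertical}(2). By part (1) of that lemma, $M'\preceq D_t+\frac34tL$. Thus $(1+2t)L-M-M'$ is big. The definition of $\theta$ gives $\tau(M)+\tau(M')\le(1+2t)\theta$, so $\tau(M')\le3t\tau$. Therefore
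\[
\tau(D_t)\le\tau_f(D_t)+5m\,\tau(M')\le(1+15m)t\tau\le16mt\tau.
\]
This proves \eqref{eq:ind}.

For $t=t_0$ we obtain
\[
mt_0^{m-1}(L^+)^{m-1}\cdot N^+\le(N^++t_0L^+)^m\le\vol(D_{t_0})\le(16mt_0\tau)^m.
\]
By the choice of $t_0$, this gives $m(L^+)^{m-1}\cdot N^+<(L^+)^m$. By Siu's criterion \cite[Theorem 2.2.15]{Laz}, $L^+-N^+$ is big. Since $L$ and $N$ are movable, its pushforward to $Z$ is $L-N=M$. So $M$ is big.

\smallskip
\emph{Step 4: $\Pic(F)$ is torsion-free.} By flattening, we may assume that every divisor of $W$ whose image in $B$ has codimension at least two is $\pi$-exceptional. We may also assume that the reduced exceptional divisor $E$ of $\pi$ has simple normal crossings. Put $E_F=E|_F$.

The divisor $\pi^*M|_F$ is big, and it is supported on $E_F$ because $M$ is vertical. So $E_F$ is big. Since $K_Z\sim0$, the variety $Z$ is canonical, so $K_W$ and $K_F$ have nonzero sections. By Lemma \ref{lem:torsion} and \eqref{eq:la}, it remains to show that
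\begin{equation}\label{eq:small}
\tau(K_F+E_F)\le3\lambda a.
\end{equation}

Fix a rational number $\lambda'\in(2\lambda,3\lambda)$. By Proposition \ref{prop:base}, there is a $\Q$-divisor $H'$ close to $\lambda H$ such that $K_B+H'$ and $\lambda'L-f^*H'$ are big. The sheaf $\mathcal E=g_*\cO(p(K_{W/B}+E))$ is weakly positive for each $p\ge1$, since $(W,E)$ is lc \cite[Theorem 1.1]{Fuj}. This means that, for an ample divisor $A$ on $B$ and any $\alpha\ge1$, there is $\beta\geq 1$ such that $(\Sym^{\alpha\beta}\mathcal E)^{**}\otimes\cO(\beta A)$ is generically generated by global sections. Choose $\alpha$ so that $\alpha p(K_B+H')-A$ is integral and has a nonzero section. These data are countable in number, so we may take $x$ and $F$ general for all of them.

Let $0\ne u\in H^0(F,p(K_F+E_F))$. Then $u^{\alpha\beta}$ extends to a section of $\alpha\beta p(K_W+E+g^*H')$ over the complement of a codimension two subset of $B$. By the choice of $W$, this gives a section of $\alpha\beta pf^*H'$ on $Z$. Take a power of it, and multiply by a power of a fixed section of a multiple of $\lambda'L-f^*H'$. We obtain a section of $kp\lambda'L$, for some $k$, whose restriction to $F$ is nonzero and has order $k\ord_x(u)$ at $x$. By \eqref{eq:res}, $\ord_x(u)\le p\lambda'a$. This proves \eqref{eq:small}.

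\smallskip
\emph{Step 5: conclusion.} The sheaf $\phi_*\cO_{\tilde Z}$ is a direct sum of torsion line bundles. By Step 4, the connected \'etale cover $\tilde W=W\times_Z\tilde Z$ of $W$ splits completely over $F$. So in the Stein factorization $\tilde W\to\tilde B\to B$, the finite map $\nu:\tilde B\to B$ has degree $\deg\phi$.

Choose a $\Q$-divisor $H''$ on $B$ such that $H''-H$ is ample and $3L-f^*H''$ is big. Sections of multiples of $\nu^*H''$ give sections of the same multiples of $\phi^*f^*H''$. By Proposition \ref{prop:base}(1),
\[
3\tau(\phi^*L)\ge\tau(\nu^*H'')\ge\vol(\nu^*H'')^{1/b}\ge(\deg\phi)^{1/b}\frac{s}{2m}.
\]
This is \eqref{eq:goal}.
\end{proof}

\section{From multiplicities to the index bound}\label{sec:final}

\subsection{The diagonal inequality}
On a product we write $D_1\boxplus D_2=p_1^*D_1+p_2^*D_2$.

\begin{lemma}\label{lem:diag}
Let $X$ be a Calabi-Yau variety of dimension $n\ge2$, let $D$ be an ample Cartier divisor, and put $t=\tau(D)/(n2^{n+1})$. Then for some $k\geq1$ there is a nonzero section of $k(D\boxplus D)$ vanishing to order at least $tk$ along the diagonal of $X_\reg\times X_\reg$.
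\end{lemma}

\begin{proof}
Apply Lemma \ref{lem:tensor}, on a small $\Q$-factorialization, to determinants of subsheaves. It shows that the reflexive cotangent sheaf of $X$ is $D$-semistable of slope zero. By the restriction theorem \cite{Fle}, there is $h$ such that $\Omega^1_X|_C$ is semistable for a general complete intersection curve $C\subset X_\reg$ of members of $|hD|$. Its symmetric powers are then semistable of degree zero.

Let $\cG\subset\Sym^i\Omega^1_{X_\reg}$ be a saturated subsheaf. Choose $C$ so that $\cG$ is a subbundle near $C$. Then $h^0(C,\cG(lD))\le\rk\cG\cdot(lD\cdot C+1)$ for $l\ge0$, and this space vanishes for $l<0$. Filtering sections by their order along $C$, we get
\begin{equation}\label{eq:count}
\begin{split}
h^0(X_\reg,\cG(lD))&\le\rk\cG\sum_{0\le e\le l/h}\binom{e+n-2}{n-2}\bigl((l-eh)h^{n-1}D^n+1\bigr)\\
&=\rk\cG\cdot(1+o(1))\frac{l^nD^n}{n!}.
\end{split}
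\end{equation}
The error term is independent of $i$ and $\cG$.

Put $V=H^0(X,kD)$, and let $V^i_x\subset V$ be the subspace of sections of order at least $i$ at $x$. Let $\cG_i\subset\Sym^i\Omega^1_{X_\reg}$ be the saturated subsheaf such that $\cG_i(kD)$ has general fibre $V_x^i/V_x^{i+1}$. Put $\epsilon=3/(n2^{n+2})$ and $j=\lceil tk\rceil$. Since $t=\frac23\epsilon\tau(D)$, for large $k$ there is a section of $\epsilon kD$ of order at least $j$ at $x$. Multiplying it by sections of $(1-\epsilon)kD$, we find
\[
\sum_{i<j}\rk\cG_i=\dim V/V_x^j\le(n\epsilon+o(1))\dim V.
\]
If an element of $V\otimes V$ vanishes to order $i$ along the diagonal, then its leading term is a section of $\cG_i(2kD)$. By \eqref{eq:count}, vanishing to order $j$ therefore imposes at most
\[
(2^nn\epsilon+o(1))(\dim V)^2=(\tfrac34+o(1))\dim(V\otimes V)
\]
linear conditions.
\end{proof}

\begin{proposition}\label{prop:diag}
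Let a finite Abelian group $G$ act faithfully on a Calabi-Yau variety $X$ of dimension $n\ge2$. Let $\phi:X\times X\to Z$ be the quotient by the diagonal action. Let $A$ be a big $\Q$-Cartier divisor on $Y=X/G$, and let $L$ be the pullback of $A\boxplus A$ to $Z$. Then
\[
\tau(\phi^*L)\le n^22^{3n+5}\,\tau(L).
\]
\end{proposition}

\begin{proof}
Let $D$ be the pullback of $A$ to $X$, so that $\phi^*L=D\boxplus D$. Passing to the ample model of $D$ does not change the spaces of sections. After rescaling, we may thus assume that $A$ is ample and Cartier. Put $\tau=\tau(L)$, and note that $\tau(A)\le\tau$. Using bases of $H^0(X,kD)$ adapted to the orders of vanishing at two points, one sees that $\tau(\phi^*L)\le2\tau(D)$. So it suffices to prove
\begin{equation}\label{eq:t}
t\le n2^{2n+3}\tau,
\end{equation}
with $t$ as in Lemma \ref{lem:diag}. We may assume $t>2\tau$.

Put $V_k=H^0(Z,kL)=H^0(X\times X,k\phi^*L)^G$. Take the product of the diagonal translates of the section from Lemma \ref{lem:diag}, and then its powers. For arbitrarily large $k$, this gives $0\ne v\in V_k$ vanishing to order at least $tk$ along the diagonal. For $\gamma\in G$, the section $v_\gamma=(\gamma,1)^*v$ vanishes to the same order along the graph of $\gamma$. It lies in $V_k$ because $G$ is Abelian. Take $k$ so large that $R:=\dim V_{2k}\le2^{2n+1}\dim V_k$.

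Put $r=\lfloor2k\tau\rfloor$. By the definition of $\tau$, the jet map $V_{2k}\otimes\cO\to J^r(2k\phi^*L)$ on $X_\reg\times X_\reg$ is generically injective. Its $R$-th exterior power is a nonzero section of $\bigwedge^RJ^r(2k\phi^*L)$. Compute this section in a basis of $V_{2k}$ that extends a basis of $v_\gamma V_k$. We find that, along the graph of every $\gamma\in G$, it vanishes to order at least
\[
\mu:=(tk-r)\dim V_k\ge2^{-2n-1}Rk(t-2\tau).
\]
Its first nonzero graded component is a section of $(\Omega^1)^{\otimes w}\otimes\cO(2kR\,\phi^*L)$ with $w\le rR$, and it vanishes at least to the same orders.

Restrict this component to $\{x\}\times X_\reg$ for very general $x$, where the cotangent bundle of the product is $\cO^{\oplus n}\oplus\Omega^1_X$. Projecting to a direct summand, we get a nonzero section of $(\Omega^1_{X_\reg})^{\otimes w'}\otimes\cO(2kRD)$ with $w'\le2kR\tau$. It vanishes to order at least $\mu$ at each point of the orbit $S=Gx$. By Lemma \ref{lem:tensor}, $\sigma^*D-uE_S$ is pseudoeffective for
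\[
u=2^{-2n-2}(t-2\tau)-(n-1)\tau.
\]
If $0<u'<u$ is rational, then $\sigma^*D-u'E_S$ is big. So some $lD$ has a section of order at least $lu'$ at each point of $S$. Its norm is a section of $l|G|A$ of order at least $l|G|u'$ at the image of $x$. Hence $u\le\tau(A)\le\tau$, which gives \eqref{eq:t}.
\end{proof}

\subsection{Free actions on Calabi-Yau varieties}
Put $\kappa_n=(2n)^{52n^2}$. We shall use Takayama's theorem \cite{Tak}: a resolution of a klt space induces an isomorphism of fundamental groups.

\begin{proposition}\label{prop:gor}
Let $Y$ be a Calabi-Yau variety of dimension $n\ge2$ with $K_Y\sim0$. Let $X\to Y$ be a connected finite \'etale Galois cover with Abelian group $G$, and assume $q(X)=0$. Then $|G|\le\kappa_n$.
\end{proposition}

\begin{proof}
Replace $Y$ by a $\Q$-factorial projective birational contraction of it with the least possible Picard number. By \cite{Tak}, the cover is replaced by a birational \'etale cover. It still has $q=0$, since klt singularities are rational. The MMP for a big divisor on $Y$ now consists of flips, so every big divisor on $Y$ is movable.

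Let $\phi:X\times X\to Z$ be the diagonal quotient, and let $\iota$ exchange the factors. Both $\phi$ and $Z\to Y\times Y$ are \'etale. So $Z$ is Calabi-Yau with $K_Z\sim0$.

Let $L$ be a Weil $\Q$-divisor on $Z$. A resolution $\hat X$ of $X$ has $q=0$, so $\Pic(\hat X\times\hat X)=\Pic(\hat X)^2$. Hence $\phi^*L\sim_\Q D_1\boxplus D_2$ for some Weil $\Q$-divisors $D_i$ on $X$. Averaging over $G$ shows that $L$ is $\Q$-linearly equivalent to the pullback of a divisor $A_1\boxplus A_2$ on $Y\times Y$. Thus $Z$ is $\Q$-factorial. If $L$ is big, then so are $A_1$ and $A_2$, and $L$ is movable. If $\iota^*L\sim_\Q L$, we may take $A_1=A_2$.

We can therefore apply Theorem \ref{thm:growth} with $m=2n$, and then Proposition \ref{prop:diag} to the resulting divisor $L$. This gives
\[
|G|^{1/m}\le m^{11m}\cdot n^22^{3n+5}\le m^{13m}.
\]
Hence $|G|\le m^{13m^2}=\kappa_n$.
\end{proof}

We use the proposition in the following form.
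\begin{itemize}
\item[$(*)$] Let a finite group $\Gamma$ act on a Calabi-Yau variety $S$ with $K_S\sim0$, $q(S)=0$ and $\dim S\geq2$, preserving the volume form. Let $\rho$ be a homomorphism from $\Gamma$ to an Abelian group which kills every element that has a fixed point. Then $|\rho(\Gamma)|\le\kappa_{\dim S}$.
\end{itemize}
Indeed, a nontrivial volume-preserving automorphism of finite order fixes no divisor pointwise. So $S/\Gamma$ is Calabi-Yau with trivial canonical divisor, and $S/\ker\rho\to S/\Gamma$ is \'etale.

\begin{proof}[Proof of Theorem \ref{thm:free}]
(1) By the decomposition theorem \cite[Theorem 1.5]{HP}, $X$ has a quasi-\'etale cover $A\times S$, where $A$ is an Abelian variety and $S=\prod_{i=1}^rS_i$. Each $S_i$ has dimension $n_i\ge2$ and trivial canonical divisor. Its algebra of reflexive forms is generated by a volume form or by a symplectic form, and its tangent sheaf is stable \cite[Proposition 8.20]{GKPa}. These properties persist on quasi-\'etale covers.

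By \cite[Theorem 1.3]{FGSWb}, the groups $\pi_1((S_i)_\reg)$ are finite, so we may assume that they are trivial. Then every quasi-\'etale cover of $A\times S$ has the form $A'\times S$. Hence we may assume that $A\times S\to X/G$ is Galois, with group $\Gamma$. The surjection $\rho:\Gamma\to G$ kills every element that has a fixed point.

There are no nonzero homomorphisms between the pullbacks of the tangent sheaves of different factors, so $\End(T_{A\times S})=\End(T_A)\times\C^r$. It follows that $\Gamma$ acts separately on $A$ and $S$, and permutes the factors $S_i$. Let $P$ be the group of linear parts of its action on $A$. By Minkowski's theorem, a finite subgroup of $\mathrm{GL}_k(\Z)$ has order at most $(2k)!$. So $|P|\le(4n)!$. Define subgroups $\Gamma\supset\Gamma_0\supset\Gamma_1\supset\Gamma_2$ as follows:
\begin{itemize}
\item $\Gamma_0$ consists of the elements that preserve each $S_i$ and translate $A$;
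\item $\Gamma_1$ consists of the elements of $\Gamma_0$ that act trivially on $A$;
\item $\Gamma_2$ consists of the elements of $\Gamma_1$ that preserve the volume form of $S$.
\end{itemize}
Then $[\Gamma:\Gamma_0]\le n!\,|P|$, and $|\rho(\Gamma_2)|\le\kappa_n$ by $(*)$.

The group $\Gamma_0/\Gamma_1\subset A$ is generated by at most $2n$ elements. Its surjection onto $\rho(\Gamma_0)/\rho(\Gamma_1)$ is $P$-invariant, because $G$ is Abelian. Since $q(X/G)=0$, the group $P$ has no invariants in $H^1(A,\cO_A)$, and so $\sum_{p\in P}p=0$ in $\End(A)$. Thus $|P|$ annihilates $\rho(\Gamma_0)/\rho(\Gamma_1)$, and this group has order at most $|P|^{2n}$.

The group $\Gamma_1/\Gamma_2$ is cyclic, generated by the class of some $\gamma$. Let $N_i$ be the greatest common divisor of the integers $j$ such that $\gamma^j$ has a fixed point on $S_i$. If $\gamma^{j_i}$ has a fixed point on $S_i$ for each $i$, then $\gamma^{j_1\cdots j_r}$ has one on $A\times S$. So the order of $\rho(\gamma)$ divides $\prod N_i$.

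Suppose $N_i>1$, so that $\gamma$ has no fixed point on $S_i$. Reflexive forms extend to an equivariant resolution of $S_i$ \cite{GKKP}. By the holomorphic Lefschetz formula, the alternating trace of $\gamma$ on them vanishes. If $\zeta$ is the eigenvalue of $\gamma$ on the generating form, this reads
\[
1+(-1)^{n_i}\zeta=0\qquad\text{or}\qquad1+\zeta+\dots+\zeta^{n_i/2}=0.
\]
In both cases $\gamma^e$ preserves the volume form of $S_i$ for some $1\le e\le n_i$. Applying $(*)$ to $\langle\gamma^e\rangle\subset\langle\gamma\rangle\to\Z/N_i$ gives $N_i\le n_i\kappa_{n_i}$. Hence $\prod N_i\le2^n\kappa_n$.

Since $(4n)!\le(2n)^{6n}$ for $n\ge2$, we conclude that
\[
|G|\le n!\,((4n)!)^{2n+1}\,2^n\kappa_n^2\le(2n)^{n+15n^2+104n^2}\le(2n)^{120n^2}.
\]

(2) By \cite{Pyb}, there is an absolute constant $\varepsilon>0$ such that every finite group $G$ has an Abelian subgroup of order at least $2^{\varepsilon\sqrt{\log|G|}}$. Apply (1) to this subgroup.
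\end{proof}

\subsection{Final step of the proof of the main theorem}

\begin{lemma}\label{lem:reduce}
Let $(X,\Delta)$ be as in Theorem \ref{thm:main}. There is a Calabi-Yau variety $V$ of dimension at most $n$ and a surjection $\pi_1(V)\to\pi_1(X)$, which is an isomorphism if $X$ is klt.
\end{lemma}

\begin{proof}
Let $M\to X$ be a resolution on which the MRC fibration is a morphism $\phi:M\to Y$ of compact K\"ahler manifolds. The map $\pi_1(M)\to\pi_1(X)$ is surjective, and it is bijective if $X$ is klt \cite{Tak}. Also $\pi_1(M)\simeq\pi_1(Y)$, since the general fibre is rationally connected; see \cite[Theorem 5.2]{Kol93} and \cite{BC}. We may assume $\dim Y>0$.

By \cite[Proposition 3.2(a)]{FGSWa} and the discussion following it, $K_Y\sim_\Q D\ge0$, where $\phi^*D$ is exceptional over $X$. An effective exceptional divisor is its own negative part in the divisorial Zariski decomposition \cite{Bou}. Let $D_i$ be a component of $D$, and let $D_i'$ be a component of $\phi^*D_i$ that dominates $D_i$, with multiplicity $e$. Pulling back almost positive currents gives, for the minimal multiplicities,
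\[
0<\nu(\phi^*K_Y,D_i')\le e\,\nu(K_Y,D_i).
\]
So, for a K\"ahler class $\omega$ and small $t>0$, every $D_i$ occurs in the negative part of $K_Y+t\omega$.

By \cite[Theorems 1.1 and 1.5]{HX}, the MMP with scaling for the pseudoeffective class $K_Y+t\omega$ ends with a log terminal model $Y'$, which is a compact K\"ahler klt variety. It contracts the negative part, and hence $D$. Thus $K_{Y'}\sim_\Q0$; compare \cite[Theorem 6.3]{MZ}. By \cite{Tak}, $\pi_1(Y')\simeq\pi_1(Y)$. Finally, by \cite[Theorem B]{BGL}, $Y'$ has arbitrarily small locally trivial deformations $V$ that are projective. Such a $V$ is a Calabi-Yau variety homeomorphic to $Y'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Lemma \ref{lem:reduce}, it suffices to find a normal subgroup $\Z^{2q}$ of the stated index in $\Gamma=\pi_1(V)$. By \cite[Theorem 1.2]{FGSWb}, $V$ has a finite \'etale cover $A\times S$, where $A$ is an Abelian variety of some dimension $q$ and $S$ is a simply connected Calabi-Yau variety. We may assume that this cover is Galois.

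The group $\Gamma$ acts freely on $\C^q\times S$. Since $S$ is compact, the action descends to $\C^q$. There it is affine, because it normalizes the lattice $\pi_1(A)$. Its kernel $T$ meets $\pi_1(A)$ trivially, so $T$ is finite. It acts freely on $\{0\}\times S$, and $q(S)=0$. Theorem \ref{thm:free} gives
\[
|T|\le\exp(c_1n^4\log^22n).
\]
Let $\Gamma_1\subset\Gamma$ be the subgroup acting on $\C^q$ by translations. Then $\Gamma_1/T\simeq\Z^{2q}$, and $[\Gamma:\Gamma_1]\le(4n)!$ by Minkowski's theorem.

Let $\Gamma_2$ be the centralizer of $T$ in $\Gamma_1$. The image of $\Gamma_1$ in the outer automorphism group of $T$ is Abelian and generated by $2q$ elements. Every automorphism of $T$ has order at most $|T|$ by \cite{Hor}. Hence $[\Gamma_1:\Gamma_2]\le|T|^{2q+1}$.

Commutators in $\Gamma_2$ lie in the central subgroup $T\cap\Gamma_2$. So $\gamma\mapsto\gamma^{2|T|}$ is an endomorphism of $\Gamma_2$ with kernel $T\cap\Gamma_2$. Its image $\Lambda$ is isomorphic to $\Z^{2q}$, is normal in $\Gamma$, and has index at most $|T|(2|T|)^{2q}$ in $\Gamma_2$. Altogether
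\[
[\Gamma:\Lambda]\le(4n)!\,(2|T|)^{4n+2}\le\exp(c\,n^5\log^22n).\qedhere
\]
\end{proof}

\appendix

\section{The fibration generated by short curves}\label{app:short}

We prove items (1) and (2) of Proposition \ref{prop:short}. Let $k_0\subset\C$ be a countable algebraically closed field over which $W$ and $L^+$ are defined. Call a point of $W$ \emph{generic} if it lies on no proper subvariety defined over $k_0$. The group $\Aut(\C/k_0)$ acts transitively on generic points and preserves shortness.

\smallskip
\emph{Construction of $f$.} Let $A\subset W$ be an irreducible subvariety and $x\in A$. Call $(A,x)$ \emph{saturated} if there is a countable union $\Sigma\not\ni x$ of closed subsets of $A$ such that every $z\in A\setminus\Sigma$ is generic and all short curves at $z$ lie in $A$. For example, $(W,x)$ is saturated when $x$ is generic. Let $d$ be the least dimension of a saturated pair. By transitivity, every generic $x$ belongs to a saturated pair $(A_x,x)$ of dimension $d$.

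This pair is unique. Indeed, let $(A',x)$ be another one, and let $A''$ be a component of $A_x\cap A'$ through $x$. A very general $z\in A''$ avoids both exceptional sets and the other components of $A_x\cap A'$. So $(A'',z)$ is saturated, and $A_x=A''=A'$ by minimality.

By uniqueness, $A_x$ is defined over $k_0(x)$. Hence there is a rational map $f$ from $W$ to its Hilbert scheme, defined over $k_0$, with $f(z)=[A_z]$ for all generic $z$. We have $A_z=A_x$ for very general $z\in A_x$. Conversely, a generic $z$ with $f(z)=f(x)$ lies in $A_z=A_x$, and such points are dense in the fibre through $x$. So $f$ is a fibration onto its image, and its fibre through $x$ is $A_x$. This proves (2).

\smallskip
\emph{Differentiation.} Resolve $f$ over $k_0$, so that $F=A_x$ is smooth. It is defined over the algebraic closure $K\subset\C$ of $k_0(f(x))$, and no generic point lies on a proper $K$-subvariety of $F$. Put $V=H^0(F,kL^+|_F)$, and let $V^j_z$ be the subspace of sections of order at least $j$ at $z$. We claim that, for generic $z\in F$ and $j\geq1$,
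\begin{equation}\label{eq:diff}
V_x^j\subset V_z^1\quad\Longrightarrow\quad V_x^{j+e-1}\subset V_z^e\ \text{ for all }e\ge1.
\end{equation}

Let $I\subset F\times F$ be the smallest $K$-subvariety containing $(x,z)$. It is smooth at $(x,z)$, and its second projection is submersive there. The spaces $V^i_{x'}$ form vector bundles, defined over $K$, for $x'$ near $x$. So the hypothesis of \eqref{eq:diff} holds at all nearby points of $I$. Choose a local holomorphic section $z'\mapsto(x(z'),z')$ of $I$ through $(x,z)$. We prove $V^{j+e-1}_{x(z')}\subset V^e_{z'}$ for all $z'$ near $z$, by induction on $e$.

Let $v_{z'}\in V^{j+e}_{x(z')}$ depend holomorphically on $z'$. Both $v_{z'}$ and its first derivatives in the parameter $z'$ lie in $V^{j+e-1}_{x(z')}$, hence in $V^e_{z'}$. Now differentiate the identities $(\partial^\beta v_{z'})(z')=0$, $|\beta|<e$, with respect to $z'$. The terms coming from the parameter vanish, so $v_{z'}\in V^{e+1}_{z'}$. This proves \eqref{eq:diff}.

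\smallskip
\emph{Proof of (1).} Put $j_0=\lfloor ks\rfloor+1$, and let $\Bs_j\subset F$ be the common zero locus of $V^j_x$. For $j\ge1$, the local dimensions $\dim_x\Bs_j$ are nondecreasing and lie between $0$ and $d$. So there is $j\in\{j_0,2j_0,\dots,(d+1)j_0\}$ with $\dim_x\Bs_j=\dim_x\Bs_{j+j_0}$. Let $A$ be a component of $\Bs_j$ through $x$ of this dimension. It is also a component of $\Bs_{j+j_0}$.

A very general point $z\in A$ is generic and lies on no other component of $\Bs_{j+j_0}$. By \eqref{eq:diff}, $V_x^{j+j_0}\subset V_z^{j_0}$. A short curve at $z$ lies in $F$, and all sections in $V_z^{j_0}$ vanish on it because $j_0>ks$. So it lies in $\Bs_{j+j_0}$, and hence in $A$. Thus $(A,z)$ is saturated, and $A=F$ by the minimality of $d$. This means $V_x^j=0$. Since $j\le(d+1)(ks+1)$, letting $k\to\infty$ gives $\tau_f(L)\le(d+1)s$. \qed

\section{Examples}\label{app:ex}

\begin{example}
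Take a product of $\lfloor n/2\rfloor$ bielliptic surfaces with holonomy $\Z/6$, and multiply by an elliptic curve if $n$ is odd. Every Abelian subgroup of finite index in its fundamental group consists of translations. So its index is at least $6^{\lfloor n/2\rfloor}$.
\end{example}

\begin{example}
Hypersurfaces built from Sylvester's sequence are a well-known source of extremal Calabi-Yau varieties; see \cite{ETW}. Let $s_0=2$ and $s_{i+1}=s_0\cdots s_i+1$. Fix $n\ge2$ and put $d=s_0\cdots s_n\ge2^{2^n}$. Consider
\[
V=\{x_0^{s_0}+\dots+x_n^{s_n}+x_{n+1}^d=0\}\subset\mathbb P(d/s_0,\dots,d/s_n,1).
\]
This hypersurface is quasi-smooth and well formed, and the weights add up to $d$. So $V$ is a Calabi-Yau $n$-fold with $q(V)=0$. The group $\mu_d$ acts faithfully through the last coordinate. Thus Theorem \ref{thm:free} fails for actions with fixed points.

The diagonal action on $V\times V$ is free in codimension one and fixes a smooth point. Hence $X=(V\times V)/\mu_d$ is Calabi-Yau, and the surjection $\pi_1(X_\reg)\to\mu_d$ splits. Every torsion-free subgroup of $\pi_1(X_\reg)$ therefore has index at least $2^{2^n}$.
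\end{example}

\begin{example}
Let $E_1,E_2$ be elliptic curves, with points $t_i\in E_i$ of order $N$. Let $L_i$ be the pullback of an ample line bundle on $E_i/\langle t_i\rangle$. The $\mathbb P^1$-bundle $P=\mathbb P(p_1^*L_1\oplus p_2^*L_2)$ over $E_1\times E_2$ has two disjoint sections $D_1,D_2$ with $K_P+D_1+D_2\sim0$. The tautological bundle defines a birational morphism $P\to V$ which contracts $D_i$ onto $E_i$ and is an isomorphism elsewhere.

The threefold $V$ is lc with $K_V\sim0$. It is simply connected, since the contraction kills both factors of $\pi_1(P)=\pi_1(E_1)\times\pi_1(E_2)$. Translation by $(t_1,t_2)$ lifts to a free action of $\Z/N$ on $V$. The quotient is an lc threefold with numerically trivial canonical divisor and fundamental group $\Z/N$. So the last assertion of Theorem \ref{thm:main} needs the klt assumption.
\end{example}

\begin{thebibliography}{FGSWb}

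\bibitem[AI]{AI} F. Ambro and A. Ito, \emph{Successive minima of line bundles}, Adv. Math. 365 (2020).

\bibitem[BGL]{BGL} B. Bakker, H. Guenancia and C. Lehn, \emph{Algebraic approximation and the decomposition theorem for K\"ahler Calabi-Yau varieties}, Invent. Math. 228 (2022).

\bibitem[BCHM]{BCHM} C. Birkar, P. Cascini, C. Hacon and J. McKernan, \emph{Existence of minimal models for varieties of log general type}, J. Amer. Math. Soc. 23 (2010).

\bibitem[Bou]{Bou} S. Boucksom, \emph{Divisorial Zariski decompositions on compact complex manifolds}, Ann. Sci. \'Ec. Norm. Sup\'er. 37 (2004).

\bibitem[BDPP]{BDPP} S. Boucksom, J.-P. Demailly, M. P\u aun and T. Peternell, \emph{The pseudo-effective cone of a compact K\"ahler manifold and varieties of negative Kodaira dimension}, J. Algebraic Geom. 22 (2013).

\bibitem[BF]{BF} L. Braun and F. Figueroa, \emph{Fundamental groups and coregularity: klt pairs with trivial and nef log-anticanonical class}, arXiv:2610.21358.

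\bibitem[BC]{BC} Y. Brunebarbe and F. Campana, \emph{Fundamental group and pluridifferentials on compact K\"ahler manifolds}, Mosc. Math. J. 16 (2016).

\bibitem[CP]{CP} F. Campana and M. P\u aun, \emph{Foliations with positive slopes and birational stability of orbifold cotangent bundles}, Publ. Math. IH\'ES 129 (2019).

\bibitem[EKL]{EKL} L. Ein, O. K\"uchle and R. Lazarsfeld, \emph{Local positivity of ample line bundles}, J. Differential Geom. 42 (1995).

\bibitem[ETW]{ETW} L. Esser, B. Totaro and C. Wang, \emph{Calabi-Yau varieties of large index}, arXiv:2209.04597.

\bibitem[Fle]{Fle} H. Flenner, \emph{Restrictions of semistable bundles on projective varieties}, Comment. Math. Helv. 59 (1984).

\bibitem[FGSWa]{FGSWa} X. Fu, B. Guo, J. Song and J. Wang, \emph{Fundamental groups of compact K\"ahler varieties with nef anticanonical bundle}, arXiv:2602.07420.

\bibitem[FGSWb]{FGSWb} X. Fu, B. Guo, J. Song and J. Wang, \emph{Fundamental groups of Calabi-Yau spaces}, arXiv:2610.09269.

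\bibitem[FS]{FS} X. Fu and J. Song, \emph{Twisted K\"ahler-Einstein metrics and orbifold fundamental groups for log canonical pair}, arXiv:2612.04996.

\bibitem[Fuj]{Fuj} O. Fujino, \emph{Notes on the weak positivity theorems}, Adv. Stud. Pure Math. 74 (2017).

\bibitem[GLM]{GLM} C. Gachet, Z. Liu and J. Moraga, \emph{Fundamental groups of log Calabi-Yau surfaces}, arXiv:2312.03981.

\bibitem[GKKP]{GKKP} D. Greb, S. Kebekus, S. Kov\'acs and T. Peternell, \emph{Differential forms on log canonical spaces}, Publ. Math. IH\'ES 114 (2011).

\bibitem[GKPa]{GKPa} D. Greb, S. Kebekus and T. Peternell, \emph{Singular spaces with trivial canonical class}, Adv. Stud. Pure Math. 70 (2016).

\bibitem[GKPb]{GKPb} D. Greb, S. Kebekus and T. Peternell, \emph{Movable curves and semistable sheaves}, Int. Math. Res. Not. (2016).

\bibitem[GSS]{GSS} B. Guo, J. Song and J. Sturm, \emph{Ricci entropy, RCD structures and K\"ahler spaces}, arXiv:2609.28986.

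\bibitem[HX]{HX} C. Hacon and L. Xie, \emph{On the K\"ahler MMP and the transcendental base-point-free theorem}, arXiv:2607.24986.

\bibitem[HP]{HP} A. H\"oring and T. Peternell, \emph{Algebraic integrability of foliations with numerically trivial canonical bundle}, Invent. Math. 216 (2019).

\bibitem[Hor]{Hor} M. V. Horo\v sevski\u\i, \emph{On automorphisms of finite groups}, Math. USSR-Sb. 22 (1974).

\bibitem[HK]{HK} J.-M. Hwang and J. Keum, \emph{Seshadri-exceptional foliations}, Math. Ann. 325 (2003).

\bibitem[Jet]{Jet} \emph{Jet estimates and canonical non-vanishing -- A survey}, arXiv:2612.21064.

\bibitem[KW]{KW} V. Kapovitch and B. Wilking, \emph{Structure of fundamental groups of manifolds with Ricci curvature bounded below}, arXiv:1105.5955.

\bibitem[Kol93]{Kol93} J. Koll\'ar, \emph{Shafarevich maps and plurigenera of algebraic varieties}, Invent. Math. 113 (1993).

\bibitem[Kol96]{Kol96} J. Koll\'ar, \emph{Rational curves on algebraic varieties}, Springer, 1996.

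\bibitem[Laz]{Laz} R. Lazarsfeld, \emph{Positivity in algebraic geometry I, II}, Springer, 2004.

\bibitem[MZ]{MZ} S. Matsumura and G. Zhong, \emph{Positivity of compact K\"ahler varieties admitting an int-amplified endomorphism}, arXiv:2609.09869.

\bibitem[Nak]{Nak} M. Nakamaye, \emph{Seshadri constants at very general points}, Trans. Amer. Math. Soc. 357 (2005).

\bibitem[OAIa]{OAIa} OpenAI, \emph{The abelianity conjecture for special compact K\"ahler manifolds}, preprint, 2026, github.com/openai/math.

\bibitem[OAIb]{OAIb} OpenAI, \emph{Uniform indices for semi-log-canonical log Calabi-Yau pairs}, preprint, 2026, github.com/openai/math.

\bibitem[Pau97]{Pau97} M. P\u aun, \emph{Sur le groupe fondamental des vari\'et\'es k\"ahl\'eriennes compactes \`a classe de Ricci num\'eriquement effective}, C. R. Acad. Sci. Paris 324 (1997).

\bibitem[Pau17]{Pau17} M. P\u aun, \emph{Relative adjoint transcendental classes and Albanese map of compact K\"ahler manifolds with nef Ricci curvature}, Adv. Stud. Pure Math. 74 (2017).

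\bibitem[Pyb]{Pyb} L. Pyber, \emph{How abelian is a finite group?}, in: The Mathematics of Paul Erd\H os I, Springer, 1997.

\bibitem[Tak]{Tak} S. Takayama, \emph{Local simple connectedness of resolutions of log-terminal singularities}, Internat. J. Math. 14 (2003).

\bibitem[UI]{UI} \emph{Uniform indices and effective Iitaka fibrations}, arXiv:2612.25064.

\bibitem[Xu]{Xu} K. Xu, \emph{Picard ranks and Hodge numbers of Calabi-Yau varieties}, arXiv:2611.30618.

\end{thebibliography}

\end{document}
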